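\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\def\e{\varepsilon}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\HH{{\mathbb H}}
\def\pc{{\mathfrak p}^{\C}}
\def\kc{{\mathfrak k}^{\C}}
\def\ac{{\mathfrak a}^{\C}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Bubbling points and generic finiteness]{Classification of bubbling points and generic finiteness for harmonic maps from surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Harmonic maps, Blow-up analysis, Pohozaev identity, Dirichlet problem.}
\subjclass[2020]{58E20, 53C43, 35B44.}

\begin{abstract}
We determine the points at which bubbles can be attached, locally, to a given harmonic map from a surface into $S^n$ or $SU(n)$. For $S^n$ they are exactly the multiple zeros of the Hopf differential, and for $SU(n)$ exactly the points over which the spectral curve is singular. Nothing is assumed about the bubble tree. Combining this with a selection process near the boundary, we prove that the Dirichlet problem
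$$
\Delta u+|\nabla u|^2u=0\quad\mathrm{in}~\Sigma,\qquad u=\gamma\quad\mathrm{on}~\partial\Sigma
$$
for maps into $S^n$ has only finitely many solutions below any energy level when $\gamma$ is generic.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the loss of compactness for the equation
\begin{equation}\label{eq}
\Delta u+|\nabla u|^2u=0,\qquad u:\Sigma\to S^n\subset\R^{n+1},\quad n\geq2,
\end{equation}
where $\Sigma$ is a Riemann surface, and for its analogue with values in a symmetric space of compact type. The solutions are the harmonic maps, that is, the critical points of the energy $E(u)=\frac12\int_\Sigma|\nabla u|^2$. They describe minimal surfaces, Gauss maps of constant mean curvature surfaces and the classical fields of two-dimensional sigma models.
\medskip

By the work of Sacks and Uhlenbeck \cite{su}, harmonic maps of bounded energy subconverge to a harmonic map $u$ away from finitely many points. The energy lost at each of these points is carried by a tree of harmonic spheres, see \cite{jo,pa}. This theory does not say which limits actually occur. In particular it leaves open the following question: \emph{given $u$, at which points can bubbles form?} The corresponding converse problem for Yang--Mills connections is discussed in \cite{wy}.
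\medskip

Several obstructions are known. Topping \cite{to} proved a repulsion estimate for bubbles of opposite orientation for maps between two-spheres. Yin \cite{yin} obtained relations between the first derivatives of $u$ and of a single bubble at the point where they touch. Qian and Yin \cite{qy} recently strengthened these relations for compact homogeneous targets. Rupflin \cite{ru} excluded several configurations made of two harmonic spheres, and a general gluing framework is proposed in \cite{wa}. The obstructions in \cite{yin,qy,ru} are formulated for one bubble and involve that bubble, and they are not shown to be sufficient. For the target $S^2$, away from the zeros of the Hopf differential, \eqref{eq} reduces to the scalar sinh-Gordon equation, whose local masses were classified in \cite{jwyz,jwy}. In general no such scalar reduction is available.
\medskip

The same difficulty appears in the Dirichlet problem. On the disc, constant boundary data have only the constant solution \cite{le}, and nonconstant data have at least two solutions \cite{bc,jo2,bec}. For some special data all the solutions can be listed \cite{ghhlw}. One expects generic data to have finitely many solutions of bounded energy, by analogy with the results of B\"ohme and Tromba \cite{bt} and White \cite{wh} on minimal surfaces. The Sard--Smale theorem makes the solutions isolated, but it does not prevent them from accumulating at a bubble tree.

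\

We now state our results. Let $u$ be a harmonic map into a closed manifold, defined near a point $p$. We call $p$ a \emph{bubbling point} of $u$ if there are a closed disc $\overline B$ centered at $p$ and harmonic maps $u_k$ on $\overline B$ such that
\begin{equation}\label{bub}
E(u_k)\leq C,\qquad u_k\to u~\text{ in }C^\infty_{loc}(\overline B\setminus\{p\}),\qquad \max_{\overline B}|\nabla u_k|\to\infty .
\end{equation}
For a solution of \eqref{eq} and a holomorphic coordinate $z$, the function
$$
q=u_z\cdot u_z
$$
is holomorphic, and $q\,dz^2$ is the Hopf differential of $u$.

\begin{theorem}\label{th1}
Let $u$ be a harmonic map into $S^n$, $n\geq2$. Then $p$ is a bubbling point of $u$ if and only if $q(p)=q'(p)=0$.
\end{theorem}

For a harmonic map into $SU(n)$, the function
$$
P(z,\mu)=\det\Bigl(\mu-\tfrac12u^{-1}u_z\Bigr)
$$
is holomorphic, and its zero set is the spectral curve of $u$. The curve is \emph{singular over} $p$ if $P=P_\mu=P_z=0$ at some point $(p,\mu_0)$.

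\begin{theorem}\label{th2}
\emph{(a)} Let $u$ be a harmonic map into $SU(n)$, $n\geq2$. Then $p$ is a bubbling point of $u$ if and only if the spectral curve of $u$ is singular over $p$.

\emph{(b)} Let $u$ be a harmonic map into any symmetric space of compact type. If $u_z(p)$ is regular semisimple (see Section~\ref{s:poh}), then $p$ is not a bubbling point of $u$.
\end{theorem}

\begin{remark}
On a closed surface of genus $g\geq1$, a nonzero Hopf differential has $4g-4$ zeros. Hence harmonic maps into $S^n$ of bounded energy, whose weak limit is not weakly conformal, bubble at no more than $2g-2$ points, however large the energy is. On a torus they converge smoothly.
\end{remark}

\begin{remark}
The ``if'' parts of Theorems \ref{th1} and \ref{th2} are local statements, and on a closed surface there are further obstructions, see for instance \cite{ew}. We classify the points at which some bubble tree can be attached, and not the trees themselves.
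\end{remark}

Next, let $\Sigma$ be a compact connected Riemann surface with smooth nonempty boundary. A finite energy solution of \eqref{eq} with boundary value $\gamma\in C^3(\partial\Sigma,S^n)$ is smooth in the interior and belongs to $C^{2,\alpha}(\Sigma)$, by \cite{he,qi} and elliptic estimates. We call it a \emph{harmonic extension} of $\gamma$. It is \emph{nondegenerate} if no nonzero Jacobi field vanishes on $\partial\Sigma$.

\begin{theorem}\label{th3}
Let $u_k$ be harmonic extensions of $\gamma_k$, with $E(u_k)\leq C$ and $\gamma_k\to\gamma$ in $C^3(\partial\Sigma,S^n)$. Suppose that $u_k\rightharpoonup u$ in $H^1$. If the Hopf differential of $u$ does not vanish at $p\in\partial\Sigma$, then a subsequence converges to $u$ in $C^2$ near $p$.
\end{theorem}

Theorems \ref{th1} and \ref{th3} show that bubbling imposes a condition of positive codimension on the weak limit alone. This gives our main global result.

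\begin{theorem}\label{th4}
Let $n\geq2$. For every $\Lambda>0$ there is an open and dense set $\mathcal U_\Lambda\subset C^\infty(\partial\Sigma,S^n)$ such that each $\gamma\in\mathcal U_\Lambda$ has only finitely many harmonic extensions with $E\leq\Lambda$, and they are all nondegenerate. Consequently, for $\gamma$ in a residual set, the same holds at every energy level.
\end{theorem}

The proofs use no information on the individual bubbles. They rest on Pohozaev identities of second order, which express the energy in a disc through boundary terms. For $q\equiv1$ the underlying conservation law goes back to Pohlmeyer \cite{po}, see \cite{bps} for symmetric spaces. Formulas for the action in terms of a spectral cover are also used in the physics literature \cite{jw}. The sufficiency is proved with the loop group method of Dorfmeister, Pedit and Wu \cite{dpw}, by inserting removable poles in the potential. Such poles were studied for the target $S^2$ in \cite{dh}.

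Near the boundary, the Pohozaev identity can be used only after the solution has been controlled on a curve around the bubbles. For this we adapt the selection process, the division of the bubbles into groups and the Green's function estimates of Lin, Wei and Zhang \cite{lwz} and Jevnikar, Wei and Yang \cite{jwy}. Here the groups are formed with respect to the hyperbolic distance.
\medskip

Section \ref{s:poh} contains the Pohozaev identities and the necessary conditions for interior bubbling. In Section \ref{s:con} we construct bubbling sequences and complete the proofs of Theorems \ref{th1} and \ref{th2}. Sections \ref{s:sel} and \ref{s:asy} treat the boundary, and Theorem \ref{th4} is proved in Section \ref{s:gen}.

\

\begin{center}\textbf{Notation}\end{center}

\

We write $z=x+iy$, $\HH=\{y>0\}$, $B_r=\{|z|<r\}$ and $B_r^+=B_r\cap\HH$. The dot denotes the complex bilinear extension of the Euclidean product. Integrals over plane domains are taken with respect to $dx\,dy$. Constants $C$ do not depend on $k$, and we pass to subsequences without changing notation.

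We use three results of \cite{su}. Isolated interior singularities of finite energy are removable. A nonconstant harmonic map on $\C$ has energy at least $\e_0>0$. Under \eqref{bub}, any weak limit of the measures $|\nabla u_k|^2dx\,dy$ has an atom at $p$.

\section{Pohozaev identities and the exclusion of interior bubbles}\label{s:poh}

In this section and the next one we take $p=0$. We start with the sphere, and set
$$
e=u_z\cdot u_{\bar z}=\tfrac14|\nabla u|^2,\qquad T=u_{zz}\cdot u_{zz}.
$$

\begin{proposition}\label{pr:poh}
Let $u$ solve \eqref{eq} and let $w$ be holomorphic, both near a closed disc $\overline D$. Then
\begin{equation}\label{poh}
\int_D(2w'q+3wq')\,e=\frac i2\int_{\partial D}w\,\bigl(T\,dz+2qe\,d\bar z\bigr).
\end{equation}
\end{proposition}

\begin{proof}
Equation \eqref{eq} reads $u_{z\bar z}=-eu$. Since $u_{zz}\cdot u=-q$ and $2u_{zz}\cdot u_z=q'$, we have
$$
T_{\bar z}=2u_{zz}\cdot(-e_zu-eu_z)=2qe_z-q'e .
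$$
Hence $(2w'q+3wq')e=2(wqe)_z-(wT)_{\bar z}$, and \eqref{poh} follows from Stokes' theorem.
\end{proof}

\noindent{\em Proof of the ``only if'' part of Theorem \ref{th1}.} Assume \eqref{bub}, and let $D\Subset B$ be a disc centered at $0$. We have $e_k\rightharpoonup e+\tau\delta_0$ with $\tau>0$. By Cauchy's formula, $q_k\to q$ in $C^1(\overline D)$. The right-hand side of \eqref{poh} for $u_k$ converges to the one for $u$. Therefore
$$
\bigl(2w'(0)q(0)+3w(0)q'(0)\bigr)\tau=0 .
$$
It remains to take $w=z$ and $w=1$. \hfill$\square$

\

We turn to symmetric spaces. Maps from a disc lift to coverings, so we may take the target to be $G/K$, with $G$ compact, connected and semisimple and $K$ the fixed group of an involution $\sigma$. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the corresponding splitting, and let $\langle\,,\rangle$ be the complex bilinear extension of the invariant inner product. For a lift $F$ of $u$ to $G$ we write
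$$
F^{-1}dF=(a+\phi)\,dz+(b+\psi)\,d\bar z,\qquad a,b\in\kc,\quad\phi,\psi\in\pc .
$$
Thus $\phi$ represents $u_z$, and $e=\langle\phi,\psi\rangle=\frac14|\nabla u|^2$. Harmonicity and the Maurer--Cartan equation give
\begin{equation}\label{sys}
\phi_{\bar z}+[b,\phi]=0,\qquad\psi_z+[a,\psi]=0,\qquad a_{\bar z}-b_z+[b,a]=[\phi,\psi].
\end{equation}
Both \eqref{sys} and $e$ are invariant under smooth $K^\C$-valued gauge transformations.

Let $\mathfrak a\subset\mathfrak p$ be maximal abelian, with Weyl group $W$. An element of $\ac$ is regular if no restricted root vanishes on it. The $K^\C$-conjugates of such elements are called \emph{regular semisimple}. The invariant polynomials define a map $\chi:\pc\to\ac/W$, whose fiber over a regular point is a single orbit \cite{kr}. By \eqref{sys}, $\chi(\phi)$ is holomorphic.

Suppose that $\phi$ is regular semisimple on a disc. We may choose a gauge in which $\phi$ is a holomorphic map into $\ac$. Let $X$ be a primitive of this map, with values in $\ac$. We have the orthogonal decomposition
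$$
\kc=\mathfrak m\oplus[\phi,\pc],\qquad[\phi,\pc]=\bigoplus_{\alpha>0}\mathfrak k_\alpha ,
$$
where $\mathfrak m$ is the centralizer of $\ac$ and $\alpha$ runs over the positive restricted roots. Let $Z$ be the component of $a$ in $[\phi,\pc]$, and let $\Theta$ act on $\mathfrak k_\alpha$ as multiplication by $\alpha(X)/\alpha(\phi)$. We set
\begin{equation}\label{UV}
U=\langle X,\psi\rangle,\qquad V=\tfrac12\langle\Theta Z,Z\rangle .
\end{equation}

These objects can be described in any gauge. The element $X$ is conjugated together with $\phi$. The operator $\Theta$ on $[\phi,\pc]$ is determined by $[\phi,\Theta Y]=[X,Y]$. Finally, $Z$ is the only element of $[\phi,\pc]$ for which $\phi_z+[a,\phi]-[Z,\phi]$ commutes with $\phi$. It follows that $U$ and $V$ are continuous functions of the $2$-jet of $u$ and of the chosen representatives of $\phi$ and $X$ in $\ac$. We also have, in any gauge,
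\begin{equation}\label{DX}
X_z+[a,X]=\phi+[Z,X].
\end{equation}

\begin{lemma}\label{le:UV}
Where $\phi$ is regular semisimple, $e=U_z-V_{\bar z}$.
\end{lemma}

\begin{proof}
In the gauge with $\phi\in\ac$, the first equation in \eqref{sys} gives $b\in\mathfrak m$, and the third gives $Z_{\bar z}+[b,Z]=[\phi,\psi]$. By the second one,
$$
U_z=e-\langle[X,Z],\psi\rangle=e+\langle\Theta Z,[\phi,\psi]\rangle=e+\langle\Theta Z,Z_{\bar z}+[b,Z]\rangle .
$$
The operator $\Theta$ is symmetric, holomorphic in $z$, and commutes with the skew operator $\ad b$. So the last term equals $V_{\bar z}$.
\end{proof}

\noindent{\em Proof of Theorem \ref{th2}(b).} Assume \eqref{bub}, and choose a disc $D\Subset B$ centered at $0$ with $\chi(\phi)$ regular on $\overline D$. By the maximum principle, $\chi(\phi_k)\to\chi(\phi)$ uniformly on $\overline D$. Hence $\phi_k$ is regular semisimple on $\overline D$ for large $k$, and the representatives of $\phi_k$ and $X_k$ in $\ac$ can be chosen to converge. Then $U_k\to U$ and $V_k\to V$ on $\partial D$. Lemma \ref{le:UV} gives $\int_De_k\to\int_De$, a contradiction. \hfill$\square$

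\

We regard $SU(n)$ as the quotient of $SU(n)\times SU(n)$ by the diagonal. Then $\kc$ and $\pc$ are both identified with $\mathfrak{sl}_n(\C)$, we may take $\langle Y,Y'\rangle=-\tr(YY')$, and $\phi$ is conjugate to $\frac12u^{-1}u_z$. We allow gauge transformations in $GL_n(\C)$, since scalars do not affect \eqref{UV}.

Let $\mathcal C$ be the spectral curve. Away from the branch points, let $\pi_1,\dots,\pi_n$ be the eigenprojections of $\phi$. For a function $f$ on $\mathcal C$, with values $f_j$ on the sheets, put $f(\phi)=\sum_jf_j\pi_j$. If $h$ is holomorphic on $\mathcal C$ and $dh=\mu\,dz$, then $X=h(\phi)$ defines single-valued functions $U$ and $V$ away from the branch points. Let $Z^0$ and $V^0$ be the quantities $Z$ and $V$ computed with $a=0$ and with $\phi$ equal to the companion matrix of $P(z,\cdot)$. The function $V^0$ is holomorphic away from the branch points, and it depends only on $P$ and $h$.

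\begin{proposition}\label{pr:branch}
Suppose that $\mathcal C$ is nonsingular over a closed disc $\overline D$ and unbranched over $\partial D$, and let $h$ be as above. Then
\begin{equation}\label{poh2}
\int_De=\frac i2\int_{\partial D}\bigl(U\,d\bar z+(V-V^0)\,dz\bigr).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{le:UV}, it suffices to show that $U$ and $V-V^0$ are bounded near each branch point $z_0$. Choose a gauge near $z_0$ with $b=0$, so that $\phi$ is holomorphic. Let $Q(z,\mu)$ be the adjugate matrix of $\mu-\phi(z)$. Then
\begin{equation}\label{adj}
P_\mu=\tr Q,\qquad P_z=-\tr(Q\phi').
\end{equation}
Hence $Q\neq0$ on $\mathcal C$, so all eigenspaces of $\phi(z_0)$ are lines and $\phi(z_0)$ has a cyclic vector. After a holomorphic change of gauge, $\phi$ is the companion matrix of $P$.

The form $dz/P_\mu=-d\mu/P_z$ is holomorphic on $\mathcal C$, and $\pi_j=Q/P_\mu$ on the $j$-th sheet. If $f$ is holomorphic on $\mathcal C$, then $f(\phi)\,dz$ is the sum over the sheets of the holomorphic form $fQ\,dz/P_\mu$. So $f(\phi)$ is holomorphic across $z_0$. In particular $X$ is holomorphic and $U$ is bounded.

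Since $a_{\bar z}=[\phi,\psi]$, the functions $\tr(\phi^ja)$ are holomorphic. Thus $\tr(Qa)\,dz/P_\mu$ is a holomorphic form on $\mathcal C$. Near the fiber over $z_0$ we write it as $-df$, and we apply the gauge transformation $g=\exp f(\phi)$. It fixes $\phi$ and replaces $a$ by $g^{-1}ag+g^{-1}g'$. As $\tr(\pi_jg^{-1}g')=f_j'$, in the new gauge we have $\tr(\pi_ja)=0$ for every $j$.

So $a$ is orthogonal to all powers of $\phi$, also at $z_0$ by continuity. Since $\phi$ is cyclic, $\ad\phi$ has constant rank, and its image is the orthogonal complement of these powers. Therefore $a=[\phi,c]$ for some smooth matrix function $c$. Now $Z=Z^0+a$ and $\Theta a=[X,c]$. Moreover $[Z^0,X]=X'-\phi$ by \eqref{DX}. It follows that
$$
V-V^0=\langle Z^0,\Theta a\rangle+\tfrac12\langle\Theta a,a\rangle=\langle X'-\phi,c\rangle+\tfrac12\langle[X,c],a\rangle ,
$$
which is bounded.
\end{proof}

\noindent{\em Proof of the ``only if'' part of Theorem \ref{th2}(a).} Assume \eqref{bub}, with $\mathcal C$ nonsingular over $0$. Over a small closed disc $\overline D$ centered at $0$, the curve $\mathcal C$ is a disjoint union of smooth closed discs, unbranched over $\partial D$. The coefficients of $P_k$ are holomorphic, so they converge to those of $P$ near $\overline D$. Thus for large $k$ the curves $\mathcal C_k$ have the same properties, and they converge smoothly to $\mathcal C$. We can therefore choose primitives $h_k$ of $\mu\,dz$ on $\mathcal C_k$ which converge to a primitive $h$ on $\mathcal C$. All the boundary terms in \eqref{poh2} converge. Hence $\int_De_k\to\int_De$, a contradiction. \hfill$\square$

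\section{Construction of bubbling sequences and proof of Theorems \ref{th1} and \ref{th2}}\label{s:con}

Let $\mathcal LG^\C$ be the Banach Lie group of $H^1$ loops $g:S^1\to G^\C$ with $g(-\lambda)=\sigma(g(\lambda))$. Let $\mathcal LG$ be the subgroup of $G$-valued loops, and $\mathcal L^+$ the subgroup of loops that extend holomorphically to $|\lambda|<1$. We quote the following facts from \cite{dpw}.
\begin{enumerate}
\item[(F1)] $\mathcal LG^\C=\mathcal LG\cdot\mathcal L^+$. The formula $\Pi(Fg_+)=F(1)K$ defines a smooth map $\Pi:\mathcal LG^\C\to G/K$, invariant under right multiplication by $\mathcal L^+$.
\item[(F2)] Let $\Psi$ be a holomorphic map into $\mathcal LG^\C$ with $\Psi^{-1}\Psi'=\lambda^{-1}\eta(z)$ and $\eta(z)\in\pc$. Then $\Pi(\Psi)$ is harmonic, and its field $\phi$ is pointwise $K^\C$-conjugate to the potential $\eta$.
\item[(F3)] Near $0$, every harmonic map with $u(0)=K$ is of this form, with $\eta$ holomorphic and $\Psi(0)=1$.
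\end{enumerate}

Let $\eta$ be meromorphic with values in $\pc$. We say that a pole $c$ is \emph{admissible} if
$$
\eta=-\frac{tN}{(z-c)^2}+\tilde\eta,\qquad(\ad N)^j\tilde\eta=O\bigl((z-c)^j\bigr)\quad\text{for all }j\geq1,
$$
where $t\in\C\setminus\{0\}$, $N\in\pc\setminus\{0\}$ is nilpotent and $\tilde\eta$ is holomorphic near $c$. We set
$$
\Gamma(\zeta)=\exp\bigl(\lambda^{-1}N/\zeta\bigr),\qquad\zeta=(z-c)/t .
$$

\begin{lemma}\label{le:pole}
Near an admissible pole, every solution of $\Psi^{-1}\Psi'=\lambda^{-1}\eta$ has the form $\Psi=\hat\Psi\,\Gamma(\zeta)$, with $\hat\Psi$ holomorphic across $c$. In particular $\Psi$ is single-valued. The harmonic map $\Pi(\Psi)$ extends smoothly across $c$.
\end{lemma}

\begin{proof}
The map $\hat\Psi=\Psi\Gamma^{-1}$ satisfies
$$
\hat\Psi^{-1}\hat\Psi'=\lambda^{-1}\mathrm{Ad}_\Gamma\tilde\eta=\sum_{j\geq0}\frac{t^j\lambda^{-1-j}}{j!\,(z-c)^j}(\ad N)^j\tilde\eta .
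$$
The sum is finite and holomorphic at $c$, which proves the first claim.

By \cite{kr}, $N$ belongs to an $\mathfrak{sl}_2$-triple whose nilpotent elements lie in $\pc$ and whose semisimple element lies in $\kc$. Let $\iota:SL_2(\C)\to G^\C$ be the associated homomorphism. Then
$$
\Gamma(\zeta)=\iota\begin{pmatrix}1&\lambda^{-1}\zeta^{-1}\\0&1\end{pmatrix}
=\iota\begin{pmatrix}0&\lambda^{-1}\\-\lambda&\zeta\end{pmatrix}\,\iota\begin{pmatrix}\zeta&0\\\lambda&\zeta^{-1}\end{pmatrix}.
$$
The first factor is a holomorphic map from $\C$ into $\mathcal LG^\C$, and the second lies in $\mathcal L^+$ for $\zeta\neq0$. We conclude by (F1).
\end{proof}

Let $u=\Pi(\Psi)$ be as in (F3), on a neighborhood of $\overline B_r$. We shall use two families of potentials $\eta_\delta$, for small $\delta>0$. In both of them:
\begin{itemize}
\item all the poles are admissible, and they tend to $0$ as $\delta\to0$;
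\item at each pole, $N$ is fixed while $c$ and $t$ depend smoothly on $\delta$;
\item away from $z=0$, $\eta_\delta$ is smooth in $\delta$ up to $\delta=0$, where it equals $\eta$.
\end{itemize}
Let $\Psi_\delta$ be the solution with $\Psi_\delta(r)=\Psi(r)$, and set $u_\delta=\Pi(\Psi_\delta)$. By Lemma \ref{le:pole} and its proof, $u_\delta$ is harmonic on $\overline B_r$ and smooth in $(z,\delta)$ for $\delta>0$. On compact subsets of $\overline B_r\setminus\{0\}$ it is smooth up to $\delta=0$, where it equals $u$. The first variation formula then gives
$$
\frac d{d\delta}E(u_\delta)=\int_{\partial B_r}\langle\partial_\nu u_\delta,\partial_\delta u_\delta\rangle\,ds=O(1),
$$
so the energies are bounded. Suppose in addition that at one of the poles
\begin{equation}\label{hat}
t_\delta\to0,\qquad\hat\Psi_\delta(c_\delta+t_\delta\zeta)\to1\quad\text{locally uniformly in }\zeta\in\C .
\end{equation}
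Then $u_\delta(c_\delta+t_\delta\zeta)\to\Pi(\Gamma(\zeta))$, and this limit is nonconstant by (F2). Hence $\max|\nabla u_\delta|\to\infty$, and $0$ is a bubbling point.

\begin{proposition}\label{pr:suff}
Suppose that there is a nilpotent $N\in\pc\setminus\{0\}$ with $(\ad N)^j\eta=O(z^j)$ for all $j\geq1$. Then $0$ is a bubbling point of $u$.
\end{proposition}

\begin{proof}
Take $\eta_\delta=\eta-\delta N/z^2$. The map $\hat\Psi_\delta=\Psi_\delta\,\Gamma(z/\delta)^{-1}$ is holomorphic on $\overline B_r$ and converges to $\Psi$ on $\partial B_r$. So it converges on $\overline B_r$, which gives \eqref{hat}.
\end{proof}

\noindent{\em Proof of the ``if'' part of Theorem \ref{th2}(a).} By (F2), $P=\det(\mu-\eta)$. Let $(0,\mu_0)$ be a singular point. We look for a column $v\neq0$ and a row $\ell\neq0$ such that
\begin{equation}\label{vl}
\eta(0)v=\mu_0v,\qquad\ell\eta(0)=\mu_0\ell,\qquad\ell v=0,\qquad\ell\eta'(0)v=0 .
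\end{equation}
If $\mu_0-\eta(0)$ has corank one, its adjugate has the form $v\ell$, and \eqref{vl} follows from \eqref{adj} applied to $\eta$. If the corank is at least two, choose two-dimensional subspaces of the right and left eigenspaces. The last two conditions in \eqref{vl} are then two bilinear equations on $\C P^1\times\C P^1$, and these always have a common solution.

The matrix $N=v\ell$ satisfies $N^2=0$ and $[N,\eta(0)]=0$. Moreover
$$
(\ad N)^2\eta=-2(\ell\eta v)N=O(z^2),\qquad(\ad N)^3=0 .
$$
Thus Proposition \ref{pr:suff} applies. \hfill$\square$

\

\noindent{\em Proof of the ``if'' part of Theorem \ref{th1}.} Here $G=SO(n+1)$ and $\pc=\C^n$, and $q=\eta\cdot\eta$ by (F2). A vector $N\neq0$ with $N\cdot N=0$ is nilpotent, and up to signs
$$
(\ad N)\eta=N\wedge\eta,\qquad(\ad N)^2\eta=(N\cdot\eta)N,\qquad(\ad N)^3\eta=0 .
$$
Suppose that $q(0)=q'(0)=0$. If $\eta(0)\neq0$, Proposition \ref{pr:suff} applies with $N=\eta(0)$. If $\eta(0)=0$, it applies with any null vector $N\neq0$ such that $N\cdot\eta'(0)=0$. Such a vector exists unless $n=2$ and $\eta'(0)\cdot\eta'(0)\neq0$.

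In this last case we attach two bubbles. In a basis $N_1,N_2$ of null vectors we have $\eta=zfN_1+zgN_2$, with $f(0)g(0)\neq0$. Set
$$
\eta_\delta=(z-\alpha)\frac{(z+\delta)^2}{(z-\delta)^2}\,fN_1+(z-\beta)\frac{(z-\delta)^2}{(z+\delta)^2}\,gN_2,
$$
where
$$
\alpha=\delta+\frac{\delta}{1+\delta(f'/f)(\delta)},\qquad\beta=-\delta-\frac{\delta}{1-\delta(g'/g)(-\delta)} .
$$
This choice makes the residues at $\pm\delta$ vanish. Each coefficient has a double zero at the pole of the other, so both poles are admissible. At $c_\delta=\delta$ we have $N=N_1$ and $t_\delta=(4f(0)+o(1))\delta^3$.

On the set where $|z-\delta|\geq\delta$ and $|z+\delta|\geq\delta$, we have $|\eta_\delta-\eta|\leq C\delta$. By Gronwall's lemma, $\Psi_\delta=\Psi+O(\delta)$ there. Hence $\hat\Psi_\delta=1+O(\delta)$ on the circle $|z-\delta|=\delta$, and also inside it by the maximum principle. This gives \eqref{hat} and completes the proof. \hfill$\square$

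\section{A selection process near the boundary}\label{s:sel}

We begin the proof of Theorem \ref{th3}. By the small energy estimates, in the interior and at the boundary, a subsequence converges to $u$ in $C^2$ away from finitely many points. The map $u$ is a harmonic extension of $\gamma$. In a holomorphic chart which sends $p$ to $0$ and the boundary to the real axis, we may assume that
\begin{equation}\label{bdry}
u_k\to u\ \text{ in }C^2_{loc}\bigl(\overline{B_1^+}\setminus\{0\}\bigr),\qquad u\in C^2\bigl(\overline{B_1^+}\bigr).
\end{equation}
A gradient bound would give $C^2$ convergence, by elliptic estimates. So in this section and the next one we suppose that $\max|\nabla u_k|\to\infty$ on $\overline{B_1^+}$, and we prove that $q(0)=0$.

We need the following version of Lemaire's theorem \cite{le}.

\begin{lemma}\label{le:lem}
Let $F\subset\overline\HH$ be finite. Let $v:\overline\HH\setminus F\to S^n$ be a smooth harmonic map of finite energy which is constant on $\R\setminus F$. Then $v$ is constant.
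\end{lemma}

\begin{proof}
The singularities in $\HH$ are removable. On $\R\setminus F$ we have $v_z\cdot v_z=-\frac14|v_y|^2\leq0$. By reflection, $v_z\cdot v_z$ extends to an integrable holomorphic function on $\C\setminus(F\cap\R)$. Integrability allows only simple poles, and the sign on $\R$ excludes them. So the function is entire and integrable, hence zero. Thus $v_y=0$ on $\R\setminus F$, and $v$ is constant by unique continuation \cite{ar}.
\end{proof}

\begin{proposition}\label{pr:sel}
There are sets $\mathcal S_k=\{p_1^k,\dots,p_m^k\}\subset B_1^+$, with $m\geq1$ fixed and $p_j^k\to0$, which have the following properties.
\begin{enumerate}
\item The number $s_j^k=|\nabla u_k(p_j^k)|^{-1}$ is $o(\operatorname{Im}p_j^k)$, and $u_k(p_j^k+s_j^k\,\cdot)$ converges in $C^\infty_{loc}(\C)$ to a nonconstant harmonic map.
\item $d_k|\nabla u_k|\leq C$ on $\overline{B_1^+}$, where $d_k=\operatorname{dist}(\cdot,\mathcal S_k)$.
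\end{enumerate}
\end{proposition}

\begin{proof}
Let $p_1^k$ be a maximum point of $|\nabla u_k|$. The rescaled maps have bounded gradient. They converge to a nonconstant harmonic map of finite energy, defined on the plane or on a half-plane. In the second case its boundary value is constant, which contradicts Lemma \ref{le:lem}. So (1) holds for $p_1^k$.

Suppose that some points satisfying (1) have been chosen and that (2) fails. Let $p^k$ be a maximum point of $d_k|\nabla u_k|$, and put $s^k=|\nabla u_k(p^k)|^{-1}$. Then $p^k\to0$ and $d_k(p^k)/s^k\to\infty$. Within distance $d_k(p^k)/2$ of $p^k$ we have $|\nabla u_k|\leq2/s^k$. The same argument now gives (1) for $p^k$.

We also have $|p^k-p_j^k|/s_j^k\to\infty$, since otherwise (1) for $p_j^k$ would bound $d_k|\nabla u_k|$ at $p^k$. Hence the new bubble lies in a region disjoint from the earlier ones. Each bubble has energy at least $\e_0$, so only finitely many points can be selected.
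\end{proof}

We may assume that the hyperbolic distance in $\HH$ between $p_i^k$ and $p_j^k$ either stays bounded or tends to infinity. The points at bounded distance from each other form a \emph{group}. Choose one point $x_l^k+iy_l^k$ in each group, and let $D_l^k(t)$ be the open hyperbolic disc of radius $t$ about it. For fixed $t$ and large $k$ these discs are disjoint, and the Euclidean diameter of $D_l^k(t)$ is comparable to $y_l^k$. Fix $L>1$ such that each group lies in its disc $D_l^k(L-1)$, and set
$$
\Omega_k=\overline{B_1^+}\setminus\bigcup_lD_l^k(L),\qquad M_k=1+\max_{\Omega_k}|\nabla u_k| .
$$

\begin{lemma}\label{le:small}
$\displaystyle\lim_{r\to0}\,\limsup_{k\to\infty}\,\sup_{\Omega_k\cap B_r}d_k|\nabla u_k|=0$.
\end{lemma}

\begin{proof}
Otherwise there are $z_k\in\Omega_k$ with $z_k\to0$ and $d_k(z_k)|\nabla u_k(z_k)|\geq c>0$. The hyperbolic distance from $z_k$ to $\mathcal S_k$ is at least $1$, so $\operatorname{Im}z_k\leq Cd_k(z_k)$. By Proposition \ref{pr:sel}(2), the maps $u_k(\operatorname{Re}z_k+d_k(z_k)\,\cdot)$ converge in $C^1_{loc}$ on $\overline\HH$, away from the limits of the rescaled points of $\mathcal S_k$. The limit map is constant by Lemma \ref{le:lem}. But the rescaled points $z_k$ stay bounded and at distance $1$ from the rescaled sets $\mathcal S_k$, and the gradient there is at least $c$. This is a contradiction.
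\end{proof}

\section{Asymptotic behavior around each group and proof of Theorem \ref{th3}}\label{s:asy}

We first show that a group has no effect, to leading order, on the map around it. Fix a group and drop the index $l$. Let $D(t)$ be the hyperbolic disc of radius $t$ about $i$, and define
$$
\hat u_k(\zeta)=u_k(x^k+y^k\zeta),\qquad v_k=\frac{\hat u_k-u_k(x^k)}{M_k\,y^k}.
$$

\begin{proposition}\label{pr:lin}
The maps $v_k$ converge in $C^\infty_{loc}\bigl(\HH\setminus\overline{D(L-1)}\bigr)$ to an $\R$-linear map.
\end{proposition}

\begin{proof}
\textbf{Step 1: convergence.} After rescaling, each disc $D_l^k(L)$ of another group either leaves every bounded set or shrinks to a point of $\R$. Let $F\subset\R$ be the finite set of these points, and put
$$
\mathcal O=\overline\HH\setminus\bigl(\overline{D(L-1)}\cup F\bigr).
$$
On compact subsets of $\mathcal O\setminus D(L)$ we have $|\nabla v_k|\leq1$ for large $k$, and $\nabla\hat u_k\to0$ by Lemma \ref{le:small}.

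We extend these bounds into $D(L)$. A solution of \eqref{eq} satisfies $e_z=u_{zz}\cdot u_{\bar z}$ and $e_{z\bar z}=|u_{zz}|^2-e^2$. It follows that $\Delta\log(e+\e)\geq-4e$ for every $\e>0$. Let $\mathcal G$ be the Green's function of $D(L)$. The maximum principle, applied to the energy density $\hat e_k$ of $\hat u_k$, gives
$$
\hat e_k(\zeta)\leq\Bigl(\max_{\partial D(L)}\hat e_k\Bigr)\exp\Bigl(4\int_{D(L)}\mathcal G(\zeta,\cdot)\,\hat e_k\Bigr).
$$
Let $\zeta$ stay in a compact subset of $\overline{D(L)}\setminus\overline{D(L-1)}$. The integral is then bounded: near $\zeta$ we use Proposition \ref{pr:sel}(2), and elsewhere the energy bound. Therefore, locally uniformly on the whole of $\mathcal O$, $\nabla v_k$ is bounded and $\nabla\hat u_k\to0$.

The equation for $v_k$ is $\Delta v_k=-(\nabla\hat u_k\cdot\nabla v_k)\hat u_k$. Its boundary values converge in $C^2_{loc}(\R)$ to $\xi\mapsto\xi\theta$, for some $\theta\in\R^{n+1}$. By elliptic estimates, $v_k\to v$ in $C^1_{loc}(\mathcal O)$ and smoothly in the interior. The limit satisfies $\Delta v=0$, and $|\nabla v|\leq1$ outside $D(L)$.

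\medskip\noindent\textbf{Step 2: balancing.} We claim that
\begin{equation}\label{bal}
\int_{\partial D(L)}v_\zeta\,d\zeta=0,\qquad\int_{\partial D(L)}v_\zeta\cdot v_\zeta\,d\zeta=0 .
\end{equation}
The second identity holds because $(v_k)_\zeta\cdot(v_k)_\zeta$ is holomorphic in $D(L)$. The first integral equals $\frac i2\Phi$, where $\Phi=\int_{\partial D(L)}\partial_\nu v\,ds$. Since $\operatorname{div}(\hat u_k\wedge\nabla\hat u_k)=0$ and $|\hat u_k|=1$, we have
$$
\int_{\partial D(L)}\hat u_k\wedge\partial_\nu v_k\,ds=0,\qquad\hat u_k\cdot\partial_\nu v_k=0 .
$$
On $\partial D(L)$ the maps $\hat u_k$ converge to a constant unit vector. So $\Phi$ is both parallel and orthogonal to this vector, and \eqref{bal} follows.

\medskip\noindent\textbf{Step 3: the limit is linear.} The function $v_\zeta$ is holomorphic, bounded outside $D(L)$, and has real part $\theta/2$ on $\R\setminus F$. By reflection it extends holomorphically across $\R\setminus F$, and then across $F$ and $\infty$. Thus $v_\zeta=A+g$, where $A\in\C^{n+1}$ is constant, $g$ is purely imaginary on $\R$, and $g=c/\zeta+O(\zeta^{-2})$ at infinity with $c\in i\R^{n+1}$.

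By Cauchy's theorem, the first identity in \eqref{bal} gives
$$
\mathrm{p.v.}\!\int_\R g\,d\xi+i\pi c=0 .
$$
The first term is imaginary and the second is real, so both vanish. The second identity in \eqref{bal} now gives
$$
0=\int_\R(2A\cdot g+g\cdot g)\,d\xi=-\int_\R|g|^2\,d\xi .
$$
Hence $g=0$, and $v$ is linear.
\end{proof}

We can now combine the groups, whatever their relative scales are.

\begin{proposition}\label{pr:C1}
The sequence $M_k$ is bounded, and $\max_{\Omega_k}|\nabla u_k-\nabla u|\to0$.
\end{proposition}

\begin{proof}
We fill in the discs. Let $\varrho$ be a smooth function equal to $0$ on $D(L-\frac12)$ and to $1$ near $\partial D(L)$. Set $\tilde u_k=u_k$ on $\Omega_k$. In the disc of each group, with the notation of Proposition \ref{pr:lin}, set
$$
\tilde u_k(x^k+y^k\zeta)=u_k(x^k)+M_k\,y^k\bigl(v+\varrho\,(v_k-v)\bigr)(\zeta).
$$
Then $|\Delta\tilde u_k|\leq o(1)M_k/y_l^k$ on $D_l^k(L)$. Hence, uniformly in $z$,
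\begin{equation}\label{e1}
\sum_l\int_{D_l^k(L)}\frac{|\Delta\tilde u_k|}{|z-\cdot|}=o(M_k).
\end{equation}

Let $\e\in(0,\frac12)$. By Lemma \ref{le:small} there is $r\in(0,\e)$ such that, for large $k$,
$$
|\Delta u_k(w)|=|\nabla u_k(w)|^2\leq\sum_{j=1}^m\min\Bigl\{M_k^2,\frac{\e^2}{|w-p_j^k|^2}\Bigr\},\qquad w\in\Omega_k\cap B_{2r}.
$$
By the Hardy--Littlewood rearrangement inequality,
\begin{equation}\label{e2}
\int_{\Omega_k\cap B_{2r}}\frac{|\Delta u_k|}{|z-\cdot|}\leq2\pi m\int_0^\infty\min\Bigl\{M_k^2,\frac{\e^2}{s^2}\Bigr\}\,ds=4\pi m\,\e M_k .
\end{equation}

Let $\varrho_r$ be a cut-off function supported in $B_{2r}$ and equal to $1$ on $B_r$. The function
$$
f_k=\varrho_r\bigl(\tilde u_k-u-(\gamma_k-\gamma)(x)\bigr)
$$
has compact support in $\overline\HH$ and vanishes on $\R$. By \eqref{bdry}, $\Delta f_k=\varrho_r(\Delta\tilde u_k-\Delta u)+o(1)$ uniformly. The gradient of the Green's function of $\HH$ is bounded by $C/|z-w|$. So \eqref{e1} and \eqref{e2} give
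$$
|\nabla f_k|\leq C\e M_k+Cr+o(M_k),
$$
with $C$ independent of $\e$. Outside $B_r$ we have $\nabla u_k\to\nabla u$ uniformly. Since $\e$ is arbitrary, $\max_{\Omega_k}|\nabla u_k-\nabla u|=o(M_k)$. In particular $M_k\leq C+o(M_k)$, and both claims follow.
\end{proof}

\noindent{\em Proof of Theorem \ref{th3}.} Suppose that $q(0)\neq0$. Let $D_k=D_1^k(L)$, with hyperbolic center $x^k+iy^k$. By Proposition \ref{pr:C1}, $q_k\to q(0)$ uniformly on $\partial D_k$, and hence on $\overline D_k$ by the maximum principle. We can therefore choose a holomorphic square root of $q_k$ near $\overline D_k$ and define
$$
w_k(z)=\frac12\,q_k(z)^{-3/2}\int_{x^k+iy^k}^zq_k^{1/2}\,dz .
$$
This function satisfies $2w_k'q_k+3w_kq_k'=1$ and $|w_k|\leq Cy^k$.

The circle $\partial D_k$ has length $O(y^k)$. On it, Propositions \ref{pr:lin} and \ref{pr:C1} give $e_k=O(1)$ and $|T_k|\leq C|\nabla^2u_k|^2=o\bigl((y^k)^{-2}\bigr)$. Then \eqref{poh} yields $\int_{D_k}e_k\to0$. This is impossible, since $D_k$ contains a bubble by Proposition \ref{pr:sel}(1). \hfill$\square$

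\section{Generic boundary data and proof of Theorem \ref{th4}}\label{s:gen}

We call a harmonic map on $\Sigma$ \emph{simple} if all the zeros of its Hopf differential are simple and lie in the interior. This is an open condition in $C^2(\Sigma)$, and so is nondegeneracy. Fix a conformal metric on $\Sigma$, and let $\mathcal D_u$ be the Jacobi operator. It is formally self-adjoint, and it differs from the connection Laplacian of $u^*TS^n$ by a term of order zero. In particular it has the unique continuation property \cite{ar}.

The next lemma follows the duality argument for Runge approximation, see \cite{la}.

\begin{lemma}\label{le:runge}
Let $u$ be a smooth nondegenerate harmonic map on $\Sigma$, and let $p\in\Sigma$, possibly on the boundary. Put $Y=T_{u(p)}S^n$. Then
$$
J\mapsto\bigl(J,\nabla_zJ,\nabla_z\nabla_zJ\bigr)(p)
$$
maps the space of smooth Jacobi fields on $\Sigma$ onto $Y\oplus Y^\C\oplus Y^\C$.
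\end{lemma}

\begin{proof}
Enlarge $\Sigma$ by a collar to a surface $\Sigma'$, and extend $u$ smoothly. Extend $\mathcal D_u$ by the same formula. If the collar is thin, the Dirichlet problem for $\mathcal D_u$ on $\Sigma'$ is still uniquely solvable.

If the claim fails, a nonzero linear functional of $(J,\nabla_zJ,\nabla_z\nabla_zJ)(p)$ vanishes on all smooth solutions of $\mathcal D_uJ=0$ on $\Sigma'$. It defines a distribution $\kappa\neq0$, supported at $p$ and of order at most two, whose second order part is trace-free. Solve $\mathcal D_uW=\kappa$ with $W=0$ on $\partial\Sigma'$. Green's formula gives $\int_{\partial\Sigma'}\nabla_\nu W\cdot J\,ds=0$ for every solution $J$. The boundary values of $J$ are arbitrary, so $\nabla_\nu W=0$ on $\partial\Sigma'$.

By unique continuation, $W$ is supported at $p$. Since $\mathcal D_uW$ has order at most two, $W=c\,\delta_p$ for some $c\in Y$. The second order part of $\kappa$ is then a nonzero multiple of $c\,\Delta\delta_p$, which is trace-free only if $c=0$. Thus $\kappa=0$, a contradiction.
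\end{proof}

\begin{proposition}\label{pr:res}
Let $s\geq10$ be an integer. For $\gamma$ in a residual subset of $H^{s-1/2}(\partial\Sigma,S^n)$, all harmonic extensions are simple and nondegenerate.
\end{proposition}

\begin{proof}
By elliptic regularity, these extensions belong to the set $\mathcal M$ of harmonic maps in $H^s(\Sigma,S^n)$. We describe $\mathcal M$ following the scheme of \cite{wh}. For $u\in\mathcal M$, the operator $\mathcal D_u:H^s\to H^{s-2}$, taken without boundary conditions, is onto. Indeed, its range contains the $L^2$-orthogonal complement of the Dirichlet kernel. An element of that kernel which is orthogonal to the whole range has zero Cauchy data by Green's formula, and so it vanishes.

Hence $\mathcal M$ is a smooth separable Hilbert manifold with $T_u\mathcal M=\ker\mathcal D_u$. The trace map $\pi:\mathcal M\to H^{s-1/2}(\partial\Sigma,S^n)$ is Fredholm of index zero, and its regular points form the open set $\mathcal M'$ of nondegenerate maps. By the Sard--Smale theorem \cite{sm}, $\pi(\mathcal M\setminus\mathcal M')$ is meager.

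On $\mathcal M'$ the map $\pi$ is a local diffeomorphism. By separability, it is enough to prove that the open set of simple maps is dense in $\mathcal M'$. Maps with smooth boundary values are smooth, and they are dense in $\mathcal M'$. So let $u\in\mathcal M'$ be smooth.

In a holomorphic chart, consider
$$
j(\tilde u,p)=\bigl(\tilde u,\tilde u_z,\nabla_z\tilde u_z\bigr)(p)\in\bigl\{(\omega,A,B):\ \omega\in S^n,\ A,B\in(T_\omega S^n)^\C\bigr\}.
$$
Its derivative at $u$ in the direction $J$ is $(J,\nabla_zJ,\nabla_z\nabla_zJ)(p)$, up to a curvature term in the last entry which is linear in $J(p)$. By Lemma \ref{le:runge} this derivative is onto. Since $\Sigma$ is compact, there is a finite-dimensional submanifold $\mathcal P\subset\mathcal M'$ through $u$ on which $j(\cdot,p)$ is a submersion for every $p\in\Sigma$. The map $j$ is jointly $C^1$.

We have $q=A\cdot A$ and $q'=2A\cdot B$. The set $\{A\cdot A=A\cdot B=0\}$ is the union of $\{A=0\}$, of real codimension $2n\geq4$, and of a submanifold of real codimension $4$. Its preimage in $\mathcal P\times\operatorname{int}\Sigma$ is therefore a union of two $C^1$ submanifolds of dimension at most $\dim\mathcal P-2$. In the same way, the preimage of $\{A\cdot A=0\}$ in $\mathcal P\times\partial\Sigma$ is a union of two $C^1$ submanifolds of dimension at most $\dim\mathcal P-1$. Their projections to $\mathcal P$ have measure zero. So almost every map in $\mathcal P$ is simple, and $u$ is a limit of simple maps.
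\end{proof}

\noindent{\em Proof of Theorem \ref{th4}.} Let $\mathcal V_\Lambda$ be the set of $\gamma\in C^3(\partial\Sigma,S^n)$ whose harmonic extensions with $E\leq\Lambda$ are all simple and nondegenerate. Let $\mathcal U_\Lambda$ be the set of its smooth elements.

Take $\gamma\in\mathcal V_\Lambda$ and $\gamma_k\to\gamma$ in $C^3$, and let $u_k$ be harmonic extensions of $\gamma_k$ with $E(u_k)\leq\Lambda$. A subsequence converges weakly, and in $C^2$ away from finitely many points, to a harmonic extension $u$ of $\gamma$ with $E(u)\leq\Lambda$. This map is simple. Theorem \ref{th1} excludes concentration in the interior, and Theorem \ref{th3} excludes it on the boundary. Hence a subsequence converges to $u$ in $C^2(\Sigma)$.

Along this subsequence $u_k$ is eventually simple and nondegenerate, so $\mathcal V_\Lambda$ is open in $C^3$. Taking $\gamma_k=\gamma$, we see that the extensions of $\gamma$ with $E\leq\Lambda$ form a compact set. Each of them is isolated, by nondegeneracy and the inverse function theorem. So they are finite in number.

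Finally, by Proposition \ref{pr:res}, $\mathcal V_\Lambda$ meets $H^{s-1/2}(\partial\Sigma,S^n)$ in an open and dense set for every $s\geq10$. Its smooth elements are therefore dense in each of these spaces. This means that $\mathcal U_\Lambda$ is dense in $C^\infty(\partial\Sigma,S^n)$. The last assertion of the theorem holds on the residual set $\bigcap_{\Lambda\in\mathbb N}\mathcal U_\Lambda$. \hfill$\square$

\end{document}
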